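\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb,indentfirst}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{A gap theorem for fundamental groups of\\ almost nonnegatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kapovitch and Wilking proved that a closed $n$-manifold with almost nonnegative Ricci curvature is homeomorphic to an infranilmanifold unless its fundamental group has a subgroup of bounded index with a nilpotent basis of length at most $n-1$. They conjectured that $n-1$ can be replaced by $n-2$ for almost nonnegative sectional curvature. We prove this, and more generally for almost nonnegative Ricci curvature together with any lower sectional curvature bound. The bound $n-2$ is sharp.
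\end{abstract}

\section{Introduction}

By the generalized Margulis lemma of Kapovitch and Wilking \cite[Theorem 1]{KW}, the fundamental group of a closed $n$-manifold with almost nonnegative Ricci curvature has a subgroup of index at most $C(n)$ with a nilpotent basis of length at most $n$. A \emph{nilpotent basis of length $l$} is a generating system $g_1,\dots,g_l$ with $[g_j,g_k]\in\langle g_1,\dots,g_{j-1}\rangle$ for $j<k$. A group has one exactly when it has a central series with $l$ cyclic factors, finite or infinite.

They also showed that length $n-1$ suffices unless the manifold is homeomorphic to an infranilmanifold \cite[Corollary 8.4]{KW}. In part a) of the Problem following that corollary, they conjectured that $n-2$ suffices for almost nonnegatively curved manifolds. We confirm this.

\begin{thm}\label{m1}
For every $n\ge2$ there are $\epsilon(n)>0$ and $C(n)$ with the following property. If $M$ is a closed connected Riemannian $n$-manifold with
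$$\sec(M)\diam(M)^2\ge-\epsilon(n),$$
then at least one of the following holds.

(a) $M$ is homeomorphic to an infranilmanifold.

(b) $\pi_1(M)$ has a subgroup of index at most $C(n)$ with a nilpotent basis of length at most $n-2$.
\end{thm}

Only the Ricci curvature needs to be almost nonnegative, provided the sectional curvature has some lower bound.

\begin{thm}\label{m2}
For every $n\ge2$ and $\kappa>0$ there are $\epsilon(n,\kappa)>0$ and $C(n,\kappa)$ such that the alternative of Theorem \ref{m1}, with index at most $C(n,\kappa)$, holds whenever
$$\sec(M)\diam(M)^2\ge-\kappa,\qquad \Ric(M)\diam(M)^2\ge-\epsilon(n,\kappa).$$
\end{thm}

\begin{Remark}
The length $n-2$ is attained by $S^2\times T^{n-2}$. It is also attained by $(S^3/\Z_p)\times T^{n-3}$ for large primes $p$, although there the Hirsch length is only $n-3$. The difficulty of the problem lies in counting finite cyclic factors of large order.
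\end{Remark}

\begin{Remark}
For $n\ge4$ the sectional curvature bound in Theorem \ref{m2} cannot be dropped. Anderson \cite{An2} constructed closed $n$-manifolds with bounded diameter, $|\Ric|\to0$ and $b_1=n-1$, no cover of which fibers over the circle.
\end{Remark}

Fukaya and Yamaguchi \cite{FY1} proved that $b_1(M;\Z_p)\le n$ for almost nonnegatively curved $M$ and large primes $p$, with equality only for tori. Our results give rigidity already at the value $n-1$.

\begin{cor}\label{c1}
Let $M$ be as in Theorem \ref{m2}. If $b_1(M;\Z_p)\ge n-1$ for some prime $p>C(n,\kappa)$, then $M$ is homeomorphic to an infranilmanifold.
\end{cor}

\begin{cor}\label{c2}
If $M$ is a complete nonflat $n$-manifold with $\sec\ge0$, then $\pi_1(M)$ has a subgroup with a nilpotent basis of length at most $n-2$, whose index is bounded in terms of $n$.
\end{cor}

We recall the earlier work closest to ours. Virtual nilpotency under almost nonnegative sectional curvature is due to Fukaya and Yamaguchi \cite{FY1}, who introduced the induction on the dimension of rescaled limits. Kapovitch, Petrunin and Tuschmann \cite{KPT1} bounded the index by using gradient flows of semiconcave functions. We use both ideas. Rigidity for groups of maximal rank was studied further in \cite{NZ,ZZ}. Under the curvature conditions of Theorem \ref{m2}, Huang, Huang, Wang and Zhu \cite{HHWZ} recently showed that $M$ fibers over a torus of dimension $b_1(M)$, extending Yamaguchi's theorem \cite{Y1}. The rank and the first Betti number do not see finite cyclic factors. We make no claim here about the Fukaya--Yamaguchi conjecture on abelian subgroups of bounded index, for which see \cite{KPT2,Wi}.

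We argue by contradiction with a sequence $M_i$, and examine it at a finite number of smaller and smaller scales. In \cite{FY1,KPT1,KW} one rescales at regular points of the limit spaces. This cannot give the sharp bound. For example, lens spaces can collapse to an interval with a $2$-torus as regular fiber, and one sees that the group is cyclic only at the endpoints. So we have to rescale at singular points. There are three steps.

Step 1: In Section 2 we prove a version of Yamaguchi's rescaling theorem \cite{Y2} with Lipschitz control. Near any point of a limit space there is a smaller scale at which the dimension goes up, and nearby points can be moved into a ball of that size by uniformly Lipschitz maps.

Step 2: In Section 3 we use these maps to control conjugation in $\pi_1(M_i)$ from one scale to the next. Gradient flows need not be able to leave a singular point, so the next base point is found by a recurrence argument in a finite graph. At each scale we acquire $b$ cyclic factors, while the dimension goes up by $b+e$ with $e\ge0$. We call $e$ the \emph{defect}.

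Step 3: In Sections 4 and 5 we study the case of small total defect. If it is zero, then $M_i$ is aspherical. If it is one, then a limit of the form $\R^k\times[0,a]$ occurs, and Poincar\'e duality in the fiber shows that a second dimension is lost at each end of the interval.

The group theory that we need is collected in Section 6.

\section{Gradient flows and a rescaling theorem}

We fix a nonprincipal ultrafilter on the indices $i$ and take all limits along it. Statements involving $i$ are meant for almost all $i$, and \emph{bounded} means bounded independently of $i$. We write $|xy|$ for distance, and a \emph{segment} is a minimizing geodesic. See \cite{BGP} for Alexandrov spaces.

In this section $(N_i,z_i)$ are complete $n$-manifolds with $\sec\ge-\kappa$ converging to an Alexandrov space $(Z,z)$. A \emph{push} is a sequence of maps $\Phi_i:N_i\to N_i$ that are homotopic to the identity and have bounded Lipschitz constants. A push lifts to maps of the universal covers which commute with the deck transformations and have the same Lipschitz constants. We say that $y\in Z$ \emph{can be pushed to} $y'$ if $\Phi_i(y_i)\to y'$ for some push and some, hence every, sequence $y_i\to y$. This relation is transitive.

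We use the following facts from \cite[Sections 1 and 2]{Pe}. A Lipschitz $\lambda$-concave function $g$ on a complete manifold has a gradient flow $\Phi^t$, $t\ge0$, and $\Phi^t$ is $e^{\lambda t}$-Lipschitz. Along the flow, $g$ increases at the rate $|\nabla g|^2$, and
\begin{equation}\label{grad}
|\nabla g|(y)\ge\frac{g(x)-g(y)}{|xy|}-\frac\lambda2|xy| .
\end{equation}
Gradient curves of converging, uniformly semiconcave functions converge to gradient curves in the limit space.

Fix a smooth nondecreasing function $\chi$ that is constant on $[0,\frac14]$ and satisfies $\chi(t)=t$ for $t\ge\frac12$. There is a universal $\Lambda\ge4$ such that $\rho\chi(|a\,\cdot|/\rho)$ is $(\Lambda/\rho)$-concave whenever $\sec\ge-\rho^{-2}$. When we flow along a distance function, we cut it off in this way.

\begin{lem}\label{flow}
Let $N$ be complete with $\sec\ge-\rho^{-2}$, let $x\in N$, and let $A\subset N$ be a finite set at distance at least $\frac34\rho$ from $x$. Put $g(y)=\min_{a\in A}(|ay|-|ax|)$. Suppose that $0<c<1$, $0\le r<\delta\le c\rho/\Lambda$ and
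$$g(y)\le-c|xy|\quad\text{for } r<|xy|\le\delta .$$
Then $|x\,\cdot|$ has no critical point in this annulus. If $r>0$, then each $y\in B(x,c\delta)$ is sent into $\bar B(x,r)$ by some $e^4$-Lipschitz map of $N$ homotopic to the identity.
\end{lem}

\begin{proof}
The cutoff does not change $g$ on $\bar B(x,\delta)$. Let $y$ lie in the annulus and let $a$ realize $g(y)$. If $\theta$ is the angle between segments $ya$ and $yx$, then
$$c|xy|\le|ax|-|ay|\le-|xy|\cos\theta+\frac{\Lambda}{2\rho}|xy|^2 .$$
So $\cos\theta\le-c/2$, and $y$ is not critical.

Now let $|xy|<c\delta$. Then $g(y)>-c\delta$, so the gradient curve of $g$ from $y$ never reaches distance $\delta$ from $x$. In the annulus, $g$ is negative and $|\nabla g|\ge c/2$ by (\ref{grad}). Hence the curve meets $\bar B(x,r)$ at a time $t\le4\delta/c$. Finally, $\Lambda t/\rho\le4$.
\end{proof}

\begin{lem}\label{push}
(i) If $y$ is an interior point of a segment $ay'$ in $Z$, then $y$ can be pushed to $y'$.

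(ii) If the lower curvature bounds of $N_i$ tend to $0$, then there is $R_0$ such that every point of $Z$ can be pushed to a point of $\bar B(z,R_0)$.
\end{lem}

\begin{proof}
(i) Take $a_i\to a$ and flow along $|a_i\,\cdot|$ for time $|yy'|$. The limiting gradient curve from $y$ runs along the segment.

(ii) We may assume that $Z$ is noncompact. Long segments from $z$ subconverge to rays. So there is $R_0$ such that for $|zw|\ge R_0$ some segment $zw$ makes an angle less than $\pi/6$ with a ray from $z$. Given $y$, take $\delta>2|zy|+R_0$ and $\rho=2\Lambda\delta$. If $R_0\le|zw|\le\delta$, the point $a$ at distance $\rho$ on such a ray satisfies $|aw|<\rho-0.7|zw|$ by hinge comparison. By compactness, finitely many points $a$ suffice for the whole annulus. Lift them to $N_i$ and apply Lemma \ref{flow} with $c=\frac12$.
\end{proof}

We say that a pointed space has \emph{growth at least $m$} if there is $c>0$ such that, for all $R\ge1$, the $R$-ball about the base point contains $cR^m$ points at mutual distance at least $1$.

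The next theorem modifies \cite[Theorem 3.2]{Y2}; see also \cite{SY}. We take from there the choice of the center by means of averaged distance functions (compare \cite{Ka}) and the packing argument. The scale is defined differently, so that (2) holds.

\begin{thm}\label{res}
Let $\dim Z=m\ge1$ and $q\in Z$. There are numbers $\delta>\delta'>0$, points $q_i\to q$ and numbers $0\le r_i\to0$ such that

(1) $|q_i\,\cdot|$ has no critical point $y$ with $r_i<|q_iy|\le\delta$.

\noindent If $r_i>0$, let $(X,x)$ be the limit of $(r_i^{-1}N_i,q_i)$. Then also:

(2) If $y_i\to y\in B(q,\delta')$, then some push sends $y_i$ into $\bar B(q_i,r_i)$.

(3) $\dim X>m$, and $X$ has growth at least $m$.

(4) If $Z$ splits off $\R^k$, so does $X$. If $Z=\R^m$, then $X$ is the product of $\R^m$ and a compact space.
\end{thm}

\begin{proof}
Take a finite $\frac{\pi}{12}$-net $\{\xi_\alpha\}$ in the space of directions $\Sigma_q$, which has dimension $m-1$. For small $\theta>0$, each ball $B(\xi_\alpha,\frac\pi{12})$ contains a $\theta$-separated set of at least $c_0\theta^{1-m}$ directions of segments, where $c_0>0$ does not depend on $\theta$. We fix $\theta$ small in terms of $c_0$ and $n$, and put $c=\theta/20$.

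Choose $\rho\le\kappa^{-1/2}$ smaller than the lengths of all these segments. Let $A_\alpha$ consist of the points at distance $\rho$ from $q$ on the segments belonging to $\xi_\alpha$. Put $A=\bigcup A_\alpha$, $\delta=c\rho/\Lambda$ and $\delta'=c\delta$. By hinge comparison, for each $y\in\bar B(q,\delta)$ there is $\alpha$ with
\begin{equation}\label{cone}
|ay|\le\rho-0.6|qy|\quad\text{for all }a\in A_\alpha .
\end{equation}
Choose $a_i\to a$ for each $a\in A$, and set
$$f_i(y)=\min_\alpha\frac1{|A_\alpha|}\sum_{a\in A_\alpha}|a_iy| .$$
By (\ref{cone}), there are points $q_i\to q$ that maximize $f_i$ on $B(q_i,\delta/2)$. Define
$$g_i(y)=\min_{a\in A}(|a_iy|-|a_iq_i|),\qquad
r_i=\max\{|q_iy|:\ |q_iy|\le\delta,\ g_i(y)\ge-c|q_iy|\}.$$
Then $r_i\to0$, again by (\ref{cone}). Lemma \ref{flow} gives (1) and (2).

Assume $r_i>0$, so that $X$ is nonnegatively curved. Suppose that $a$ and $a'$ are any points joined to $q$ by unique segments, and that $|w_iq_i|/r_i$ is bounded. After rescaling, segments $w_ia_i$ and $w_ia_i'$ converge to rays in $X$. Monotonicity of comparison angles gives
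\begin{equation}\label{rays}
|\gamma_a(s)\gamma_{a'}(t)|^2\ge s^2+t^2-2st\cos\angle aqa' .
\end{equation}
Directions of such segments are dense in $\Sigma_q$, and the tangent cone at $q$ has growth at least $m$. Hence so does $X$.

For $a\in A$ let $h_a=\lim(|a_i\,\cdot|-|a_iq_i|)/r_i$. This is a concave $1$-Lipschitz function on $X$ with $h_a(x)=0$. By the definition of $r_i$, there is $y\in X$ with $|xy|=1$ and $h_a(y)\ge-c$ for all $a$. Let $w$ be the midpoint of a segment $xy$. Then $h_a(w)\ge-c/2$ for all $a$.

Take $w_i$ converging to $w$, and an index $\alpha$ realizing $f_i(w_i)$. Since $f_i(w_i)\le f_i(q_i)$, the average of $h_a(w)$ over $A_\alpha$ is nonpositive. So $h_a(w)\le c/2$ for at least half of the points $a\in A_\alpha$. For such $a$, consider the limit ray $\gamma_a$ from $w$, along which $h_a$ decreases with unit speed. If $\vartheta$ is its angle with $wy$, hinge comparison gives
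$$h_a(y)\le h_a(w)-\tfrac12\cos\vartheta ,$$
so $\cos\vartheta\le3c$. The same holds for its angle with $wx$.

The space $\Sigma_w$ is a spherical suspension whose poles are the directions of $x$ and $y$. We have found $\frac12c_0\theta^{1-m}$ directions within $\theta/4$ of its equator, and they are $\theta$-separated by (\ref{rays}). So the equator is nonempty. It has curvature at least $1$ and dimension $\dim X-2$, whence
$$\tfrac12c_0\theta^{1-m}\le C(n)\,\theta^{2-\dim X}.$$
As $\theta$ is small, this forces $\dim X>m$, which proves (3).

If $Z$ splits off $\R^k$, apply (\ref{rays}) to the points $q\pm\rho e_j$, $1\le j\le k$. We get $k$ orthogonal lines through $x$, so $X=\R^k\times Y$. If $Z=\R^m$, apply it also to each $a\in A$ and its reflection in $q$. It follows that $h_a$ is a linear function of the factor $\R^m$, so it vanishes on the copy of $Y$ through $x$. But $\min_ah_a\le-c|x\,\cdot|$ outside $\bar B(x,1)$. Therefore $Y$ is compact.
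\end{proof}

\section{An induction on scales}

From now on $M_i$ are closed $n$-manifolds with bounded diameter and
\begin{equation}\label{seq}
\diam(M_i)\ge1,\qquad\sec(M_i)\ge-\kappa,\qquad\Ric(M_i)\ge-1/i,
\end{equation}
such that $\pi_1(M_i)$ has a nilpotent basis of length at most $n$. We use the invariant $\ell$ defined in Section 6, which counts the cyclic factors of unbounded order in a central series.

An isometric action is called \emph{proper} if, for every $R$, only finitely many group elements move the base point by at most $R$. It may have a finite kernel.

\begin{lem}\label{split}
Let a nilpotent group $H$ act properly on an Alexandrov space $Z$. Assume either that $Z$ is nonnegatively curved, or that $Z/H$ is compact and $Z$ is a limit of $n$-manifolds whose lower Ricci bounds tend to $0$.

(i) The torsion subgroup $T$ of $H$ is finite, and $H/T\cong\Z^b$ for some $b$.

(ii) $Z=\R^b\times Z^\perp$. The group $H$ acts on $\R^b$ by a lattice of translations and on $Z^\perp$ with bounded orbits.

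(iii) If $Z/H=\R^k\times Y$, then $Z^\perp=\R^k\times J$, and $J$ is compact if $Y$ is.

(iv) If $Z/H$ has growth at least $m$, then $Z$ has growth at least $m+b$, and $m+b\le\dim Z$.
\end{lem}

\begin{proof}
By the splitting theorem (in the second case, that of \cite{CC}), $Z=\R^l\times Z'$, where $Z'$ contains no line. As in \cite{CG}, the isometry group of $Z'$ is compact. Indeed, in the second case $Z'$ is compact. In the first case every pointed limit of $Z'$ along a divergent sequence contains a line, so no orbit is unbounded.

Thus $H$ acts properly on $\R^l$. By Bieberbach's theorem it acts cocompactly on some invariant affine subspace $\R^b$. A nilpotent crystallographic group consists of translations. This gives (i) and (ii).

In (iii), the coordinates of $\R^k$ lift to $H$-invariant affine functions on $Z$, and these are constant along $\R^b$. If $Y$ is compact, then $H$ acts cocompactly on $J$ with bounded orbits.

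For (iv) we count as in \cite{An1}. Take a subgroup $\Z^b\subset H$ whose nontrivial elements translate $\R^b$ by at least $1$. Lift a $1$-separated set from the $R$-ball of $Z/H$ to the $R$-ball of $Z$, and apply the elements of $\Z^b$ that move the base point by at most $R$. This gives a $1$-separated set of $cR^{m+b}$ points in the $2R$-ball. Such a set has at most $CR^{\dim Z}$ points, since $Z$ is nonnegatively curved or is the product of $\R^b$ and a compact space.
\end{proof}

Let $G_i$ be a normal subgroup of $\Gamma_i\subset\pi_1(M_i)$, and let $p_i\in\tilde M_i$. Distances may be measured in rescaled metrics. A sequence $\gamma_i\in\Gamma_i$ is \emph{tame} if there are maps $\phi_i:\tilde M_i\to\tilde M_i$ with bounded Lipschitz constants such that $|p_i\,\phi_i(p_i)|$ is bounded and
\begin{equation}\label{tame}
\phi_i\circ g=(\gamma_ig\gamma_i^{-1})\circ\phi_i\quad\text{for all }g\in G_i .
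\end{equation}
For example, if $|p_i\,\gamma_ip_i|$ is bounded, then $\gamma_i$ is tame, with $\phi_i=\gamma_i$.

A \emph{stage} consists of subgroups $\Gamma_i\subset\pi_1(M_i)$ of bounded index, normal subgroups $G_i\subset\Gamma_i$, points $p_i$, a rescaling of the metrics, and integers $m,d\ge0$. Write $N_i=\tilde M_i/G_i$, let $x_i$ be the image of $p_i$, and let $(X,x)=\lim(N_i,x_i)$. We require the following.

\begin{itemize}
\item[(S1)] $G_i$ is generated by elements that move $p_i$ by at most a fixed constant.
\item[(S2)] $\Gamma_i$ is generated by $G_i$ and the terms of finitely many tame sequences.
\item[(S3)] $\dim X>m$, and $X$ has growth at least $m$.
\item[(S4)] $\ell(\Gamma_i/G_i)\le m-d$.
\end{itemize}

The \emph{initial stage} has $G_i=\Gamma_i=\pi_1(M_i)$, the original metrics, and $m=d=0$. There $X$ is compact. At every other stage we require that the lower sectional curvature bounds tend to $0$.

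We pass from one stage to the next in two moves. The first one replaces $G_i$ by a smaller group.

\begin{thm}\label{group}
Given a stage, there are subgroups $G_i'\subset G_i$, normal in $\Gamma_i$, with the following properties. Write $N_i'=\tilde M_i/G_i'$ and $(Z,z)=\lim(N_i',z_i)$, where $z_i$ is the image of $p_i$.

(1) For every $\eta>0$, the group $G_i'$ is generated by elements that move each point of $B(p_i,1/\eta)$ by at most $\eta$.

(2) Let $H$ be the group of sequences in $G_i/G_i'$ that move $z_i$ by a bounded amount, two sequences being identified if they agree for almost all $i$. Then $H$ acts properly on $Z$, and $Z/H=X$. In particular, Lemma \ref{split} applies.

(3) Let $b$ be the rank of $H$, and put $m'=\dim Z=\dim X$. Then the defect $e=m'-m-b$ is nonnegative, and
$$\ell(\Gamma_i/G_i')\le m'-(d+e).$$
\end{thm}

\begin{proof}
Let $\cG$ be the group of sequences in $G_i$ that move $p_i$ by a bounded amount, with the same identification. It is nilpotent. It maps onto the limit group $L$ of $G_i$, which acts on $\lim(\tilde M_i,p_i)$ and is a Lie group by \cite{FY2}. For subgroups $K_i\subset G_i$ we write $\cG\cap K$ for the sequences in $\cG$ with terms in $K_i$.

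Let $K_i(\eta)$ be generated by the elements of $G_i$ that move each point of $B(p_i,1/\eta)$ by at most $\eta$. The identity component $L_0$ is generated by any neighborhood of the identity. So a sequence in $\cG$ with limit in $L_0$ lies in $K_i(\eta)$ for each $\eta$. If $\eta_0$ is small, all limits of generators of $K_i(\eta_0)$ lie in $L_0$. Hence
$$K_i:=K_i(\eta_0)=K_i(\eta)\quad\text{for each }0<\eta\le\eta_0 .$$
It follows from (S1) that $K_i$ is normal in $G_i$.

A compact subset of $L$ meets only finitely many cosets of $L_0$. So $H^0=\cG/(\cG\cap K)$ acts properly on $Z^0=\lim\tilde M_i/K_i$. By Lemma \ref{split}, its torsion subgroup $T$ is finite and $H^0/T\cong\Z^b$. Let $K_i^+$ be generated by $K_i$ and representatives of the elements of $T$. Then
$$K_i^+/K_i\cong T,\qquad\cG/(\cG\cap K^+)\cong\Z^b .$$
By (S1) and properness, $G_i$ is generated by $K_i$ and the terms of finitely many sequences in $\cG$.

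We claim that $K_i^+$ is normal in $\Gamma_i$. By the last remark and (S2), it suffices to show that each tame sequence $\gamma_i$ normalizes it. Let $\phi_i$ be as in (\ref{tame}), with Lipschitz constants at most $C$, and put $y_i=\phi_i(p_i)$. Then
\begin{equation}\label{conj}
|y_i\ \gamma_ig\gamma_i^{-1}y_i|\le C\,|p_i\ gp_i|\quad\text{for }g\in G_i .
\end{equation}
So conjugation by $\gamma_i$ maps $\cG$ into itself.

Let $y\in Z^0$ be the limit of the images of $y_i$. By properness, an element of $H^0$ that moves $y$ by a sufficiently small amount fixes $y$, and hence lies in $T$. Applying (\ref{conj}) to the generators of $K_i(\eta)$ with $\eta$ small, we get $\gamma_iK_i\gamma_i^{-1}\subset K_i^+$. If $t\in\cG$ represents an element of $T$, then a power of its conjugate lies in $\cG\cap K^+$. Since $\Z^b$ is torsion free, so does the conjugate itself. Thus $\gamma_iK_i^+\gamma_i^{-1}\subset K_i^+$, and equality holds by Lemma \ref{basic}.

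Let $G_i'$ be generated by the $|T|$-th powers of the elements of $K_i^+$. It is normal in $\Gamma_i$, and by Lemma \ref{basic} it is a subgroup of bounded index in $K_i$. By Schreier's lemma it is generated by words of bounded length in the generators of $K_i(\eta)$, for any $\eta\le\eta_0$. This proves (1). The group $H=\cG/(\cG\cap G')$ maps onto $H^0$ with finite kernel, which gives (2). Lemma \ref{split}(iv) gives $e\ge0$.

It remains to estimate $\ell$. The tame generators in (S2) induce endomorphisms $A_1,\dots,A_s$ of $\Z^b$. Representatives of a basis of $\Z^b$ define surjections $\Z^b\to G_i/K_i^+$, under which the $A_j$ correspond to conjugation. Since $\Gamma_i$ has nilpotency class at most $n$, every product of $n$ operators $A_j-1$ vanishes on $\cG/(\cG\cap K^+)=\Z^b$. So the $A_j$ are simultaneously unitriangular in some basis of $\Z^b$.

Hence $G_i/K_i^+$ has a series of length $b$ with cyclic factors centralized by $\Gamma_i$. Also $K_i^+/G_i'$ has bounded order. Therefore
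$$\ell(\Gamma_i/G_i')\le m-d+b=m'-(d+e).\qedhere$$
\end{proof}

The second move chooses the new base point and the new scale.

\begin{thm}\label{next}
In the situation of Theorem \ref{group}, there is $q\in Z$ such that, for the data $q_i,r_i,\delta$ given by Theorem \ref{res} in $N_i'$, one of the following holds.

(a) $r_i=0$ and $G_i'$ is trivial.

(b) $r_i>0$, and there is a stage with normal subgroups $G_i'$, base points lying over $q_i$, distances divided by $r_i$, and integers $m'$ and $d+e$.

\noindent If $Z=\R^k\times J$ with $J$ a ray or a compact interval, then $q$ can be taken in $\R^k\times\partial J$.
\end{thm}

\begin{proof}
There is a compact set $Q\subset Z$ into which every point of $Z$ can be pushed. In the case mentioned in the last sentence of the theorem, Lemma \ref{push}(i) allows us to take $Q=\{0\}\times\partial J$. Otherwise, at the initial stage the same lemma allows $Q=\{0\}\times Z^\perp$, and at later stages we use Lemma \ref{push}(ii).

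Apply Theorem \ref{res} at each point of $Q$. Choose finitely many points $q^\mu\in Q$ whose $\delta'$-balls cover $Q$, and denote the corresponding data by $q_i^\mu,r_i^\mu,\delta^\mu$. By Theorem \ref{group}(1), $G_i'=\pi_1(N_i')$ is generated by loops in $B(q_i^\mu,\delta^\mu)$. If $r_i^\mu=0$ for some $\mu$, this ball is contractible by critical point theory \cite{GS}, and (a) holds. So assume that $r_i^\mu>0$ for all $\mu$.

The group $\Gamma_i$ is generated by $G_i'$ and finitely many tame sequences $\gamma^1,\dots,\gamma^s$, namely those in (S2) and representatives of generators of $H$. Their maps $\phi^j$ descend to $N_i'$. For each $\mu$ and $j$, the limit of $\phi^j_i(q_i^\mu)$ can be pushed to one of our points, say to $q^{\mu'}$. Draw an edge from $\mu$ to $\mu'$ with label $\gamma^j$. The label of a directed path is the product of the labels of its edges, written from right to left.

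Since the graph is finite, it has a vertex $\nu$ that can be reached from every vertex reachable from $\nu$. Let $\mathcal V$ be the set of vertices reachable from $\nu$. For $\mu\in\mathcal V$ fix a path from $\nu$ to $\mu$ with label $\alpha_\mu$, and a path from $\mu$ to $\nu$ with label $\beta_\mu$. Let $\Gamma_i'$ be generated by $G_i'$ and the elements
\begin{equation}\label{loops}
\beta_\mu\alpha_\mu,\qquad\beta_{\mu'}\gamma^j\alpha_\mu ,
\end{equation}
where $\mu\in\mathcal V$, $1\le j\le s$, and $\mu'$ is the end of the edge from $\mu$ with label $\gamma^j$. Then
$$\gamma^j\alpha_\mu\Gamma_i'=\beta_{\mu'}^{-1}\Gamma_i'=\alpha_{\mu'}\Gamma_i' .$$
So the finite set of cosets $\alpha_\mu\Gamma_i'$ is preserved by all generators of $\Gamma_i$. Hence $[\Gamma_i:\Gamma_i']\le|\mathcal V|$.

Put $q=q^\nu$ and drop the superscript $\nu$. Let $p_i'\in\tilde M_i$ lie over $q_i$. Each element $\gamma$ in (\ref{loops}) is the label of a closed path at $\nu$. Compose the maps $\phi^j$ and the lifted pushes along this path. We get maps $\psi_i$ with bounded Lipschitz constants that satisfy (\ref{tame}) for $\gamma$ and $G_i'$, and whose induced maps on $N_i'$ send $q_i$ to points converging to $q$.

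After one more push, given by Theorem \ref{res}(2), these points lie in $\bar B(q_i,r_i)$. So $|p_i'\ g_i\psi_i(p_i')|\le r_i$ for some $g_i\in G_i'$. Lipschitz constants do not change under rescaling. Thus the maps $g_i\psi_i$ show that $g_i\gamma_i$ is tame in the new scale. This proves (S2) for $\Gamma_i'$.

By Theorem \ref{res}(1), loops in $B(q_i,\delta)$ can be deformed into $B(q_i,2r_i)$. There they are homotopic to products of loops of length at most $5r_i$. This proves (S1). Condition (S3) is Theorem \ref{res}(3), and (S4) follows from Theorem \ref{group}(3).
\end{proof}

\section{A covering lemma}

We define the \emph{core} of the initial stage to be $M_i$. After applying Theorem \ref{next}, the next core is the ball $B(q_i,\delta)\subset N_i'$. In case (a) it is contractible. By Theorem \ref{res}(1), the core of any stage is homotopy equivalent, by inclusion, to $B(x_i,R)\subset N_i$ for each sufficiently large fixed $R$.

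Fix a stage with core $F_i$, and let $F_i'$ be the next core. In this section we assume that
$$Z=\R^k\times J,\qquad J\text{ a point, a ray, a circle or a compact interval.}$$
By Lemma \ref{split} we may write $\R^k=\R^b\times\R^{k-b}$, where $H$ acts by translations on the first factor and linearly on the second. We consider four maps on $Z$.

\begin{itemize}
\item $u$ is the projection to $\R^k$, and $v$ is the projection to $\R^b$.
\item $\tau$ is the distance in $J$ from an endpoint, if $J$ has one.
\item $\sigma$ is the distance from $\R^b\times\{0\}\times J_0$. Here $J_0=J$ if $J$ is compact, and $J_0$ is the endpoint if $J$ is a ray.
\end{itemize}

The function $\sigma$ descends to a proper function on $X$, and $v$ descends to a map from $X$ to the torus $\R^b/H$.

On any fixed bounded region we lift $u,\tau$ to $N_i'$ and $v,\sigma$ to $N_i$, as in the proof of Yamaguchi's fibration theorem \cite{Y1}. Here is the construction. We consider $\tau$ over the interior of $J$, and $\sigma$ where it is positive. Locally, each of the scalar functions involved is a distance function up to a constant. Each point is interior to a segment along which this function increases with unit speed. Lift the local distance functions. By Toponogov's theorem, all generalized gradients of such a lift are within $o(1)$ of the direction toward a lift of the forward end of the segment. Smooth the lifts, and glue them by a partition of unity with bounded gradients. Different local lifts differ by $o(1)$, so the estimate on the gradients survives. Orthogonal segments give almost orthogonal directions.

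We obtain submersions $u_i$ and $v_i$. The pair $(u_i,\tau_i)$ is a submersion over any fixed compact part of the interior of $J$. The pair $(v_i,\sigma_i)$ is a submersion over any fixed compact range of positive values of $\sigma$.

Let $D\subset\R^k$ denote an open ball. If $J$ is compact, a \emph{box} is a set $u_i^{-1}(D)$, and we put $E_i=u_i^{-1}(0)$. This is a closed manifold of dimension $n-k$. If $J$ is a ray, a box is a set $u_i^{-1}(D)\cap\{\tau_i<t\}$ with $t>0$, and we put $E_i=u_i^{-1}(0)\cap\{\tau_i\le1\}$.

If $J$ is an interval, we define \emph{half boxes} at either end as we defined boxes for a ray. In this case the middle level of $\tau_i$ cuts $E_i$ into two compact manifolds $E_i^+$ and $E_i^-$ with common boundary. We let $E_i^+$ be the one on the side of $q$.

By Ehresmann's theorem, inclusions between fixed boxes are homotopy equivalences, and boxes have the homotopy type of $E_i$. The same holds for half boxes and $E_i^\pm$. All these sets are connected, because a connected metric ball can be inserted between a smaller and a larger one of the same kind.

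\begin{lem}\label{cover}
(i) $E_i$ is homotopy equivalent to a regular covering space of $F_i$ with deck group $H$. The equivalence commutes up to homotopy with the maps to $N_i$.

(ii) If $J$ is a point or a ray, then $F_i'\simeq E_i$. If $J$ is an interval, then $F_i'\simeq E_i^+$. These equivalences are induced by inclusions in $N_i'$.
\end{lem}

\begin{proof}
We use the following observation. If $A\subset B\subset A'\subset B'$, and the inclusions $A\subset A'$ and $B\subset B'$ are homotopy equivalences, then all these inclusions are homotopy equivalences.

For (ii), recall that $q$ lies over an endpoint of $J$ if there is one. Apply the observation to small boxes or half boxes around $q$ and to balls of small fixed radius about $q_i$.

For (i), let $U_i=\{\sigma_i<R\}\subset N_i$ with $R$ large. If $X$ is compact, this is all of $N_i$. Comparing these sets with balls about $x_i$, we get $U_i\simeq F_i$. By Ehresmann's theorem, $v_i:U_i\to\R^b/H$ is a fiber bundle.

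As $H$ is finitely presented, representatives of its generators define homomorphisms $\iota_i:H\to G_i/G_i'$. They are injective on any fixed finite subset of $H$. By properness, all elements of $G_i/G_i'$ that move $z_i$ by at most a fixed constant come from a fixed finite subset of $H$.

Choose $R_1$ so large that $U_i\subset B(x_i,R_1)$, and let $\Omega_i$ be the part of $B(z_i,R_1)\subset N_i'$ lying over $U_i$. In $H\times\Omega_i$, identify $(h,y)$ with $(h',y')$ if
$$y=\iota_i(h^{-1}h')y'\quad\text{and}\quad|z\ h^{-1}h'z|\le3R_1 .$$
By the two properties of $\iota_i$, this is an equivalence relation, and the quotient $\hat U_i$ is a regular covering of $U_i$ with deck group $H$. The formula $(h,y)\mapsto\iota_i(h)y$ defines a map $\hat U_i\to N_i'$ over $N_i$. It is injective on any fixed finite union of the pieces $\{h\}\times\Omega_i$.

The map $v_i$ lifts to a fiber bundle $\hat v_i:\hat U_i\to\R^b$, so $\hat U_i\simeq\hat v_i^{-1}(D')$ for any ball $D'\subset\R^b$. The set $\hat v_i^{-1}(D')$ embeds in $N_i'$ as an approximation of $v^{-1}(D')\cap\{\sigma<R\}$. Enlarging $D'$ and $R$ gives homotopy equivalences. Every such set lies in a box, and every box lies in such a set. So the observation gives $\hat U_i\simeq E_i$.
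\end{proof}

\section{Proof of Theorems \ref{m1} and \ref{m2}}

Theorem \ref{m1} follows from Theorem \ref{m2} with $\kappa=1$. A closed aspherical manifold with virtually nilpotent fundamental group is homeomorphic to an infranilmanifold. For $n\ne3,4$ this is due to Farrell and Hsiang \cite{FH}; see \cite[Theorem 4.14]{ZZ} for all dimensions.

Suppose that Theorem \ref{m2} fails. In view of the Margulis lemma \cite[Theorem 1]{KW}, there are then nonaspherical manifolds $M_i$ of diameter $1$ satisfying (\ref{seq}), such that no subgroup of index at most $i$ in $\pi_1(M_i)$ has a nilpotent basis of length at most $n-2$. The same lemma allows us to pass to covers of bounded degree and assume that $\pi_1(M_i)$ has a nilpotent basis of length at most $n$. By Lemma \ref{alg},
\begin{equation}\label{big}
\ell(\Gamma_i)\ge n-1\quad\text{for all subgroups $\Gamma_i\subset\pi_1(M_i)$ of bounded index.}
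\end{equation}

Start from the initial stage and apply Theorems \ref{group} and \ref{next} repeatedly. The dimension of $X$ increases each time and is at most $n$. So we obtain stages $0,1,\dots,s$, and case (a) of Theorem \ref{next} occurs at stage $s$.

We now suppress the index $i$. Denote the data of stage $j$ by $X_j,Z_j,H_j,b_j,e_j,m_j$, and its core by $F_j$. Thus $m_0=0$, $F_0=M$, the last core $F_{s+1}$ is contractible, and
$$m_{j+1}=\dim Z_j=m_j+b_j+e_j .$$
At the last stage $G'$ is trivial. So Theorem \ref{group}(3) and (\ref{big}) give
\begin{equation}\label{total}
(n-m_{s+1})+\sum_{j=0}^se_j\le1 .
\end{equation}

\begin{lem}\label{shape}
(i) If $e_0=\dots=e_{j-1}=0$, then $Z_j=\R^{m_j+b_j}\times J$, where $J$ is compact of dimension $e_j$.

(ii) If $j\ge1$, $Z_{j-1}$ splits off $\R^{m_j-1}$, and $e_j=0$, then $Z_j$ is a Euclidean space or a half-space.
\end{lem}

\begin{proof}
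(i) We use induction on $j$. The space $X_j$ is the product of $\R^{m_j}$ and a compact space. This is clear for $j=0$. For $j>0$ it follows from Theorem \ref{res}(4), because $Z_{j-1}=\R^{m_j}$. Now apply Lemma \ref{split}(iii).

(ii) By Theorem \ref{res}(4) and Lemma \ref{split}(iii), $Z_j=\R^{m_j+b_j-1}\times J$ with $\dim J=1$. By Lemma \ref{split}(iv), $Z_j$ has growth at least $m_j+b_j$. So $J$ is a line or a ray.
\end{proof}

Whenever $Z_j$ is a Euclidean space or a half-space, Lemma \ref{cover} shows that
\begin{equation}\label{tower}
F_{j+1}\text{ is homotopy equivalent to a regular $H_j$-covering of }F_j,
\end{equation}
compatibly with the maps to $M$. If all $e_j$ vanish, then all $Z_j$ are Euclidean. Since $F_{s+1}$ is contractible, $M$ is then aspherical, contrary to our assumption.

So by (\ref{total}) there is exactly one index $t$ with $e_t=1$, all other defects vanish, and $m_{s+1}=n$. By Lemma \ref{shape}(i),
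$$Z_t=\R^k\times J,\qquad k=m_{t+1}-1,$$
where $J$ is a circle or a compact interval. Let $E\subset N'$ be the closed $(n-k)$-manifold of Section 4 at stage $t$.

By (\ref{tower}) for $j<t$ and Lemma \ref{cover}(i), the map $\pi_1(E)\to\pi_1(M)$ is injective. Hence so is the map $\pi_1(P)\to\pi_1(N')=G'$ for any box $P$. Together with Theorem \ref{group}(1), this gives the following.

\medskip
$(*)$ For points $y_i$ converging to any point of $\{0\}\times J$, and any box $P$ around $0$, the group $\pi_1(P,y_i)$ is generated by loops shorter than any fixed $\eta>0$.
\medskip

If $J$ is a circle, the approximate projection to $J$ defines a surjection $\pi_1(P)\to\Z$ that kills all short loops. This contradicts $(*)$.

So $J$ is an interval. Apply $(*)$ at the end opposite to $q$. The short loops lie in a half box at that end, so $\pi_1(E^-)\to\pi_1(E)$ is onto. As $E^-$ and $E$ are connected, $H^1(E,E^-;\Z_2)=0$. By duality and excision,
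\begin{equation}\label{zero}
H_{n-k-1}(E^+;\Z_2)\cong H^1(E^+,\partial E^+;\Z_2)\cong H^1(E,E^-;\Z_2)=0 .
\end{equation}

On the other hand, $E^+\simeq F_{t+1}$ by Lemma \ref{cover}(ii). By Lemma \ref{shape}(ii) and induction, (\ref{tower}) holds for all $j>t$. So $E^+$ is aspherical, and $\pi_1(E^+)$ is polycyclic of Hirsch length
$$\sum_{j>t}b_j=m_{s+1}-m_{t+1}=n-k-1 .$$
This group is torsion free, since $E^+$ is finite dimensional. A torsion-free polycyclic group of Hirsch length $h$ is a Poincar\'e duality group of dimension $h$; see \cite[VIII.10]{Br}. Hence $H_{n-k-1}(E^+;\Z_2)=\Z_2$. This contradicts (\ref{zero}), and Theorem \ref{m2} is proved.\qed

\begin{proof}[Proof of Corollary \ref{c1}]
Suppose that (b) holds. The image of the subgroup in $H_1(M;\Z_p)$ has index less than $p$, so it is everything. The subgroup has $n-2$ generators, so $b_1(M;\Z_p)\le n-2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
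A closed aspherical manifold with $\sec\ge0$ is flat \cite{CG}, so the closed case follows from Theorem \ref{m1}. If $M$ is open, let $S$ be a soul. If $\dim S\le n-2$, apply \cite[Theorem 1]{KW} to $S$. If $\dim S=n-1$, then $M$ is locally isometric to $S\times\R$. So $S$ is not flat, and the closed case applies to it.
\end{proof}

\section{Appendix: Central series of nilpotent groups}

In this section we prove the algebraic facts used above.

\begin{lem}\label{basic}
Let $\Gamma$ have a nilpotent basis of length at most $n$, and let $K$ be a subgroup. Then the $a$-th powers of the elements of $K$ generate a subgroup of index at most $a^n$ in $K$. If $\gamma\in\Gamma$ and $\gamma K\gamma^{-1}\subset K$, then $\gamma K\gamma^{-1}=K$.
\end{lem}

\begin{proof}
Every quotient of $K$ has a series with at most $n$ cyclic factors, which gives the first claim. The second holds because the ascending chain $\gamma^{-j}K\gamma^j$ must stabilize in the polycyclic group $\Gamma$.
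\end{proof}

Let $Q_i$ be a sequence of nilpotent groups. We write $\ell(Q_i)\le l$ if there is a constant $s$ such that $Q_i$ has a central series with at most $s$ factors, all cyclic, and all but at most $l$ of them have order at most $s$. Then $\ell(Q_i)$ denotes the least such $l$.

Intersecting a series with a subgroup shows that $\ell$ does not increase on passing to subgroups. A normal subgroup of bounded order has a series of bounded length whose factors are cyclic and centralized by the ambient nilpotent group. So it contributes nothing to $\ell$.

\begin{lem}\label{alg}
If $\ell(Q_i)\le l$, then $Q_i$ has a subgroup of bounded index with a nilpotent basis of length at most $l$.
\end{lem}

\begin{proof}
We drop the index $i$. Let $1=Q^0\subset\dots\subset Q^s=Q$ be a series as in the definition, and write $Q^t=\langle Q^{t-1},g_t\rangle$. Call $t$ \emph{large} if $Q^t/Q^{t-1}$ has order greater than $s$. We construct subgroups $P^t\subset Q^t$ of bounded index such that $P^0\subset\dots\subset P^t$ is a central series of $P^t$ with cyclic factors.

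If $t$ is not large, put $P^t=P^{t-1}$. Suppose that $t$ is large. Each $Q^j$ has at most $s$ generators, so it has boundedly many subgroups of any given bounded index. Hence a bounded power of $g_t$ normalizes $P^j$ for all $j<t$.

This power acts on the cyclic group $P^j/P^{j-1}$. It acts trivially modulo the subgroup $(P^j\cap Q^{j-1})/P^{j-1}$, whose order is bounded. There are only boundedly many such automorphisms. So some bounded power $g_t^a$ with $a\ge1$ centralizes all the factors $P^j/P^{j-1}$ with $j<t$. Put $P^t=\langle P^{t-1},g_t^a\rangle$. Then
$$[Q^t:P^t]\le a\,[Q^{t-1}:P^{t-1}].$$

The group $P^s$ has bounded index in $Q$, and its series has at most $l$ nontrivial factors.
\end{proof}

\end{document}
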